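\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sg}{\mathsf g}
\newcommand{\sn}{\mathsf n}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\av}[1]{\langle #1\rangle}
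\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title{KAM tori in three-dimensional fluid equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct steady Euler flows, or magnetohydrostatic equilibria, of the form that Grad described in 1967 for domains without symmetry. The field is Lipschitz, and the pressure is a devil's staircase which varies only across a Cantor family of invariant tori. Sheared symmetric equilibria obeying an explicit stability condition persist in this form under every small deformation of the wall. In an arbitrary domain, every vacuum field with KAM tori can be made to hold such a pressure.
\end{abstract}
\maketitle

Let $\Omega$ be a smooth, compact, connected domain in $\R^3$, or a periodic channel or pipe diffeomorphic to one. We study the system
\begin{equation}\label{mhs}
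\curl B\times B=\nabla p,\quad \dv B=0\quad\text{in }\Omega,\qquad B\cdot\hat n=0\quad\text{on }\pa\Omega .
\end{equation}
It governs a plasma at rest with magnetic field $B$ and pressure $p$, and equally a steady ideal fluid with velocity $B$ and Bernoulli function $-p$. In symmetric solutions the field lines wind around nested tori. If their slope changes from torus to torus, the resonant tori are dense. For planar channels, where the resonance is a line of stagnation points, Drivas and Ginsberg \cite{DG} and Drivas, Ginsberg and Nualart \cite{DGN} showed that deforming the wall opens it into islands. In three dimensions a general deformation excites all the resonances at once. Grad \cite{Grad} argued that the pressure must then be flat around each of them, so that it could vary only on a Cantor set. We prove that such equilibria exist.

Call $S\subset\Omega$ a \emph{shell} if it has smooth, positively oriented coordinates $(s,\theta)\in[0,1]\times\T^2$, where $\T=\R/\mathbb Z$, and each of its two ends is either a component of $\pa\Omega$ (a \emph{wall}) or interior to $\Omega$. We write $\av{\cdot}$ for the average in $\theta$, identify $v\in\R^2$ with $v\cdot\pa_\theta$, and put $v\wedge\tilde v=v^1\tilde v^2-v^2\tilde v^1$. Throughout, $\omega:[0,1]\to\R^2$ is smooth and \emph{sheared}, meaning $\omega\wedge\omega'\neq0$, and $D=\omega(s)\cdot\pa_\theta$. Let $K\subset[0,1]$ be a compact set of positive measure on which, for some $\gamma,\tau>0$,
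\begin{equation}\label{dio}
|\omega(s)\cdot k|\geq\gamma|k|^{-\tau}\qquad\text{for all }k\in\mathbb Z^2\setminus\{0\}.
\end{equation}
Such a set is nowhere dense. Put $\cT=K\times\T^2$. A \emph{Cantor equilibrium} over $(\omega,K)$ is a Lipschitz solution $(B,p)$ of \eqref{mhs} on a domain $Y(\Omega)$, where $Y$ is bi-Lipschitz and is smooth in $\theta$ on $S$, such that
\begin{itemize}
\item $B\circ Y=f(s)DY$ on $\cT$ for some $f>0$, and $p\circ Y$ depends only on $s$ in $S$;
\item on each component of the complement of $Y(\cT)$, $p$ is constant and $B$ is a smooth Beltrami field, i.e.\ $\curl B$ is a constant multiple of $B$.
\end{itemize}
Thus $Y(\cT)$ consists of smooth quasi-periodic tori. The current $\curl B$ is bounded, so there are no current sheets.

The states we perturb are Lipschitz solutions $(B_0,p_0)$ which are smooth on a shell $S$ and Beltrami on each component of $\Omega\setminus S$; the case $S=\Omega$ is allowed. We assume that $S$ has Hamada coordinates: after rescaling lengths the volume element is $\rmd s\,\rmd\theta$, and
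\[
B_0=\omega(s),\qquad \curl B_0=j(s)\qquad\text{in }S .
\]
We call $B_0$ \emph{symmetric} if it is invariant under a group of isometries of $\Omega$ acting on $S$ either by all translations in $\theta$, or by all translations in $\theta^2$, in which case we require $\omega^1\neq0$. This covers shear flows, screw pinches, and axisymmetric equilibria on regular level sets of the flux function, where the coordinates come from Arnold's structure theorem \cite{AK}.

Next we define stability. Let $\cX$ be the space of $L^2$ divergence-free fields which are tangent to $\pa\Omega$ and have trivial homology, i.e.\ the fields that annihilate all closed one-forms. There is a bounded linear map $\sA:\cX\to H^1$ such that $\curl\sA q=q$ and $\sA q$ has zero tangential trace \cite{ABDG}. The function $\Psi(q)(s)=\av{(\sA q)_\theta}$ records the two fluxes of $q$. Let $\cH_0$ consist of the pairs $x=(q,\zeta)\in\cX\times L^2(S)$ with
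\[
q^s=D\zeta,\qquad\av\zeta=0,\qquad\Psi(q)=0\qquad\text{in }S.
\]
Here $q$ is a perturbation of the field and $\zeta$ is the displacement of the tori. Let $\lambda_0$ be a continuous function on $\Omega$ which is a smooth function of $s$ in $S$ and equals the Beltrami factor outside, and put $w_0=j-\lambda_0\omega$. We call $B_0$ \emph{stable} if, for some such $\lambda_0$, the following two conditions hold.
\begin{itemize}
\item[(S1)] There is $c>0$ such that on every torus of $S$, for all $q,\zeta\in L^2(\T^2)$ with $q^s=D\zeta$,
\[
\big\langle |q|^2-2\zeta\, w_0\wedge q^\theta-(w_0\wedge\omega')\zeta^2\big\rangle\geq c\,\av{|q|^2+\zeta^2}.
\]
Moreover $T_0:=\omega\wedge\omega'+\av{B_0\cdot w_0/|\nabla s|^2}$ satisfies $T_0/(\omega\wedge\omega')>0$.
\item[(S2)] If $x\in\cH_0$ and $W(x,\tilde x)=0$ for all $\tilde x\in\cH_0$, then $x=0$, where
\[
W(x,\tilde x)=\int_\Omega\big(q\cdot\tilde q-(\lambda_0q-\lambda_0'\zeta\omega)\cdot\sA\tilde q\big)
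-\int_S\big(\zeta\,w_0\wedge\tilde q^\theta+\tilde\zeta\,w_0\wedge q^\theta+(w_0\wedge\omega')\zeta\tilde\zeta\big).
\]
\end{itemize}
On smooth incompressible displacements, $W(x,x)$ is the classical second variation of the magnetic energy \cite{BFKK}; see \eqref{classical}. Condition (S2) holds in particular when this energy is positive on $\cH_0\setminus\{0\}$.

\begin{theorem}\label{thm1}
There are absolute constants $\ell\in\mathbb N$ and $a>0$ with the following property. Let $(B_0,p_0)$ be sheared, symmetric and stable. Then there are $\ve_0,C>0$ such that, for every smooth embedding $\Phi$ of $\Omega$ with $\|\Phi-{\rm id}\|_{C^\ell}\leq\ve$, $0<\ve\leq\ve_0$, the domain $\Phi(\Omega)$ carries a Cantor equilibrium $(B,p)$ over $(\omega,K)$ with
\[
\big|[0,1]\setminus K\big|+\|B\circ\Phi-B_0\|_{H^1}+\|p\circ\Phi-p_0\|_{H^1}\leq C\ve^a .
\]
The Lipschitz norms of $B$, $p$, $Y$ and $Y^{-1}$ are at most $C$.
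\end{theorem}

In the three-dimensional version of the channel of \cite{DG}, stability is automatic.

\begin{cor}\label{cor}
Theorem \ref{thm1} applies to every flow $B_0=\omega(s)$ with $\omega\wedge\omega'\neq0$ in the flat channel $[0,1]\times\T^2$.
\end{cor}

\begin{rem}[On the hypotheses]
Condition (S1) is a surface-by-surface criterion in the spirit of \cite{LRS}. Taking $\zeta=1$ and optimizing in $q$ and $\lambda_0$ turns it into Mercier's criterion \cite{Mer}, and the optimal $\lambda_0$ gives $T_0=\frac12\omega\wedge\omega'$. In a circular cylinder, (S1) with this $\lambda_0$ is exactly Suydam's criterion. In a solid torus, the theorem requires $B_0$ to be Beltrami in a core around the magnetic axis. We do not treat pressure gradients that reach the axis.
\end{rem}

The second theorem gives a small pressure but needs no nearby symmetry. We say that a smooth field $B_*$ has a \emph{KAM family} if $B_*=\omega(s)$ on $K\times\T^2$ in some interior shell, with $\omega$ sheared and $K$ a perfect set of positive measure satisfying \eqref{dio}. This is the usual conclusion of KAM theory: such families accumulate on every Diophantine invariant torus with nonzero twist of a divergence-free field \cite{Laz,Po}.

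\begin{theorem}\label{thm2}
Let $B_*$ be a smooth solution of \eqref{mhs} with $\curl B_*=\lambda B_*$, $\lambda\in\R$, which has a KAM family $(\omega,K)$. Assume that $\curl q=\lambda q$ has no nonzero solution in $\cX$, as is always the case for a vacuum field, $\lambda=0$. Then for every $\pi\in L^\infty(K)$ and all small $t>0$, the same domain $\Omega$ carries a Cantor equilibrium over $(\omega,K)$ with
\[
\|B-B_*\|_{\Lip}\leq Ct^{1/2},\qquad \frac{\rmd}{\rmd s}(p\circ Y)=t\big(1+O(t^{1/2})\big)\mathbf 1_K\,\pi ,
\]
and with $\curl B=\lambda B$ off $Y(\cT)$.
\end{theorem}

\begin{rem}[Islands and chaos]
As $t\to0$, elliptic regularity gives $B\to B_*$ in $C^\infty$ on compact subsets of $\Omega\setminus\cT$. Hence any horseshoe of $B_*$ there, and any island whose own tori form a KAM family, survives next to the pressure gradient. The Beltrami fields in thin tubes of \cite{EP} show that $\Omega$ can be a solid torus of any knot type. In Theorem \ref{thm1} the field is free to form islands in every gap of $K$, but we do not prove that a given gap contains one. Finally, the Lipschitz regularity is sharp: in a Cantor equilibrium $\nabla p$ vanishes on a dense open set, so $B\notin C^1$ unless $p$ is constant.
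\end{rem}

The closest earlier results are those of Bruno and Laurence \cite{BL} near axisymmetry, and of Enciso, Luque and Peralta-Salas \cite{ELP} far from it. Their pressure takes finitely many values, and the field jumps across a current sheet at each step. Hudson and Kraus proposed equilibria with continuous fields \cite{HK} and computed fractal pressure profiles in cylindrical symmetry \cite{KH}. Smooth nonsymmetric equilibria were found in \cite{Lortz,DEG}, and Grad's symmetry conjecture has recently been disproved \cite{GLT,Lan,EPP}. Some examples in \cite{Lan,EPP} are sheared, but their boundaries are produced by the construction. In prescribed domains one has solutions sustained by a small force \cite{CDG}, solutions obtained by relaxation with no control of invariant tori \cite{CP}, and compactly supported axisymmetric solutions \cite{Gav}. As far as we know, Theorems \ref{thm1} and \ref{thm2} are the first to give sheared equilibria with nonconstant pressure and no current sheets in an open set of domains.

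We use the parametrization method of KAM theory \cite{LGJV} and a Nash--Moser scheme with an approximate inverse \cite{Ze}. Two further devices also appear in \cite{EPP}: asking that the current be independent of $\theta$, and keeping $\zeta$ as a separate unknown in a coercive form. The difficulty here is that the current lives on a Cantor set whose position in space is unknown, so no derivative can be lost across the tori. We therefore smooth only in $\theta$, and recover Lipschitz bounds in $s$ from the equations at every step. We first set up this scheme, and then verify its hypotheses for each theorem.

\medskip
\noindent\textbf{An equation for the tori.}
After pulling back by $\Phi$, we work on $\Omega$ with a smooth metric $G$. We represent a field both by a vector density $u$ (the field times the volume element) and by a one-form $b$. The operations $\dv u$, $\curl b$, $b\cdot u$ and $u\times\xi$, for a vector $\xi$, do not involve the metric and are given by the Euclidean formulas in coordinates. We regard $\cX$ as a space of densities, so that $\cX$, $\sA$ and $\Psi$ are independent of $G$ as well. With $e_s=\pa_s$ and $v,\eta$ tangent to the tori,
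\[
(v\times e_s)\cdot q=-v\wedge q^\theta,\qquad v\times\eta=(v\wedge\eta)\,\rmd s .
\]

Fix a compact $K\subset[0,1]$ on which \eqref{dio} holds almost everywhere. Fix a Lipschitz function $\lambda$ on $\Omega$ which depends only on $s$ in $S$ and is locally constant off $\cT$. Enlarge $S$ to $S'=I\times\T^2$ by adding a collar at each end that is not a wall. Let $Z_i=\chi(s)\pa_{\theta^i}$, where $\chi=1$ on $I$ and $\chi$ is supported in a slightly larger shell. In the symmetric case the collars are chosen equivariantly. With $Z_i$ acting by Lie derivative, set
\[
|v|_r=\sum_{|\alpha|\leq r}\big(\|Z^\alpha v\|_{L^2(\Omega)}+\|Z^\alpha v\|_{L^\infty(S')}\big),\qquad [v]_r=\sum_{|\alpha|\leq r}\|\pa_\theta^\alpha v\|_{\Lip_s}.
\]
Here $\Lip_s$ is the supremum plus the Lipschitz constant in $s$, taken on $S'$ or on $\cT$.

A \emph{state} is a tuple $U=(y,u,b,f,w)$ with the following properties. The map $y:S'\to\R^3$ vanishes at the interior ends of $S'$, and $y^s=0$ on walls. We put $Y={\rm id}+y$ on $S'$ and $Y={\rm id}$ elsewhere. Next, $f\in\Lip(K)$, and $w\in L^\infty(K;\R^2)$ is viewed as a density supported on $\cT$. The density $u$ is tangent to $\pa\Omega$, and
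\begin{equation}\label{lin}
\dv u=0,\qquad\curl b=\lambda u+w,\qquad u^s=0\ \text{ on }\cT .
\end{equation}
Finally, $\|U\|_r=[y]_r+|u|_r+|b|_r+\|f\|_{\Lip}+\|w\|_{L^\infty}$ is finite for all $r$. States form a Fr\'echet space. In $S'$ the first two constraints read
\begin{equation}\label{ode}
\pa_su^s=-\dv_\theta u^\theta,\qquad\pa_sb_\theta=\pa_\theta b_s+(\lambda u+w)\times e_s,\qquad\pa_1b_2-\pa_2b_1=\lambda u^s,
\end{equation}
so $[u^s]_r+[b_\theta]_r\leq C\|U\|_{r+1}$. In particular $u^s$ and $b_\theta$ are defined on every torus.

We only consider states near a reference state $U_*$ for which $f_*\geq\frac12$ and $Y_*$ is an orientation-preserving bi-Lipschitz homeomorphism of $\Omega$. Then $Y\circ Y_*^{-1}$ is Lipschitz close to the identity and preserves the ends of $S'$, so $Y$ is also such a homeomorphism. Let
\[
\cJ=\sqrt{\det Y^*G},\qquad\sg=\cJ^{-1}Y^*G,\qquad h_{ik}=G(\pa_iY,\pa_kY)\quad(i,k=1,2),
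\]
and define $\cF(U)=E=(E_1,E_2)$ by
\begin{equation}\label{F}
E_1=b-\sg u\ \text{ on }\Omega,\qquad E_2=b_\theta-fh\omega\ \text{ on }\cT,\qquad\|E\|_r=|E_1|_r+[E_2]_r .
\end{equation}
Moser's product and composition estimates in $\theta$ give, near $U_*$,
\begin{equation}\label{moser}
\|\cF(U)\|_r\leq C_r(1+\|U\|_{r+1}),\quad\|\cF'(U)V\|_0\leq C\|V\|_1,\quad\|\cF''(U)(V,V)\|_0\leq C\|V\|_1^2 .
\end{equation}
To each state we attach the Lipschitz vector field $\sB$ along $Y|_{S'}$ determined by
\begin{equation}\label{sB}
G(\sB,\pa_iY)=b_i\quad(i=1,2),\qquad\vol(\sB,\pa_1Y,\pa_2Y)=u^s .
\end{equation}

\begin{lemma}\label{zero}
If $\cF(U)=0$, then $B=Y_\sharp(u/\cJ)$, the push-forward of $u/\cJ$, is a Cantor equilibrium. It satisfies $B\circ Y=\sB$ on $S'$ and $(p\circ Y)'=\mathbf 1_Kf\,w\wedge\omega$.
\end{lemma}
\begin{proof}
Since $E_1=0$, the form $b$ is the pullback of $G(B,\cdot)$, and $B\circ Y=\sB$. The exterior derivative commutes with bi-Lipschitz maps, so $\dv B=0$ and $\curl B=\lambda B+Y_\sharp(w/\cJ)$. Off $Y(\cT)$ the field is Beltrami and tangent to $\pa\Omega$, hence smooth. It is therefore Lipschitz on all of $\Omega$. On $\cT$, the conditions $u^s=0$ and $E_2=0$ say that $\sB=fDY$. So $\curl B\times B$ pulls back to $w\times f\omega=f(w\wedge\omega)\rmd s$. This is a gradient because each torus separates $\Omega$.
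\end{proof}

\noindent\textbf{The linearized equation.}
We look for a zero of $\cF$ in $U_*+\cV$, where $\cV$ is one of three spaces: all states, the symmetric states (when $G$ and $U_*$ are symmetric), or the states with $w=0$. Let $\Gamma\geq1$ be a number with two properties.
\begin{itemize}
\item On functions on $\cT$ with zero average, $D^{-1}$ has norm at most $C_r\Gamma$ with a fixed loss of $\theta$-derivatives, in the $L^2$, $L^\infty$, $C^{1/2}$ and Lipschitz norms in $s$. In the symmetric case this is required only for symmetric functions.
\item Each endpoint of $I$ is either a wall that belongs to $K$, or at distance at least $1/\Gamma$ from $K$.
\end{itemize}
By Fourier series, the first property holds with $\Gamma=\gamma^{-2}$ if \eqref{dio} holds on all of $K$. For symmetric functions there are no small divisors, and it holds with $\Gamma=1$.

Given $U$, let $n$ be the unit normal of the torus $Y(s,\cdot)$ on the side of increasing $s$, and let $\II_{ik}=G(\nabla_in,\pa_kY)$. On $\cT$ define
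\[
\sn=\frac{(\pa Y)^{-1}n}{f\sqrt{\det h}},\qquad e=\lambda\,\omega\times e_s-\frac{2\,\II\,\omega}{\sqrt{\det h}},\qquad T=\omega\wedge\av{h^{-1}e}.
\]
The quantities $h$, $e$, $T$ are Lipschitz in $s$, while $\sn$ and $\sg$ are only bounded. Fix $\kappa\geq0$. In Lemma \ref{newton} we reduce Newton's equation to the system
\begin{align}
q&\in\cX,\qquad q^s=D\zeta\ \text{ and }\ \av\zeta=0\ \text{ on }\cT,\label{L1}\\
\curl z&=\lambda q-\lambda'\zeta\omega+v-\kappa\mathbf 1_K\Psi(q),\label{L2}\\
z&=\sg q+w\times(\nu\sn+\eta)-E_1,\qquad\nu:=\zeta+m,\label{L3}\\
fD\eta+\dot f\omega&=h^{-1}(z_\theta+\nu e+E_2)\quad\text{on }\cT .\label{L4}
\end{align}
The unknowns are a density $q$ and a one-form $z$ on $\Omega$, a function $\zeta$ and a tangential field $\eta$ on $\cT$, and functions $m,\dot f\in\R$ and $v\in\R^2$ of $s\in K$.

Fix $t\in(0,1]$ with $|w|+|\lambda'|\leq C_0t$. Let $\cH$ be the Hilbert space of pairs $x=(q,\zeta)$ satisfying \eqref{L1}, with $\|x\|^2=\|q\|_{L^2(\Omega)}^2+t\|\zeta\|_{L^2(\cT)}^2$. Put
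\[
P=\sg q+\nu\,w\times\sn-E_1,\qquad R=f^{-1}h^{-1}(P_\theta+\nu e+E_2).
\]
For given $m$, $v$ and $E$, we seek $x\in\cH$ such that, for all $\tilde x\in\cH$,
\begin{equation}\label{weak}
\int_\Omega P\cdot\tilde q-\int_\cT(w\wedge R)\tilde\zeta-\int_\Omega(\lambda q-\lambda'\zeta\omega)\cdot\sA\tilde q+\int_K(\kappa\Psi(q)-v)\cdot\Psi(\tilde q)=0 .
\end{equation}
We write this as $\cB_Ux=L$, where $\cB_U:\cH\to\cH^*$ is the left side with $m,v,E$ set to zero. No small divisor appears in $\cB_U$. Our first hypothesis is
\begin{itemize}
\item[(A)] $\cB_U$ is invertible, $\|\cB_U^{-1}\|\leq C_0$, and $|T|\geq1/C_0$ on $K$.
\end{itemize}

Constants below may depend on $C_0$, $\kappa$, $\tau$, the norms of $G$, $\omega$ and $U_*$, and the Lipschitz norms of $\lambda$ and $Y_*^{-1}$. They do not depend on $K$, $\Gamma$ or $t$. Call a quantity \emph{controlled} in a given norm in $s$ if, for every $r$, its angular derivatives of order up to $r$ are bounded in that norm by
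\[
C_r\Gamma^{d_0}\Big(\|E\|_{r+d_0}+(1+\|U\|_{r+d_0})\big(\|E\|_{d_0}+\|m\|_{L^2}+\|v\|_{L^\infty}\big)\Big).
\]
The integer $d_0$ depends only on $\tau$ and will be increased finitely many times. At the end we fix an integer $d$ much larger than $d_0$, and we always assume $\|U-U_*\|_d\leq\delta$ with $\delta$ small. By Moser's estimates and interpolation, control is preserved by $\pa_\theta$, by $D^{-1}$, and by multiplication with coefficients of the appropriate regularity in $s$.

\begin{lemma}\label{weaklem}
Assume {\rm(A)}, let $x$ solve \eqref{weak}, and put $\eta=D^{-1}(R-\av R)$ and $z=P+w\times\eta$. Then \eqref{L1}--\eqref{L3} hold. The quantities $q,\zeta,\eta,z$ are controlled in $L^2$, and $q^s,z_\theta$ are controlled in $H^1(I)$. Consequently
\[
\cK:=\omega\wedge\av{h^{-1}(z_\theta+\zeta e+E_2)}
\]
is controlled in $C^{1/2}(K)$.
\end{lemma}
\begin{proof}
A closed one-form with zero tangential trace extends by zero to a closed form on $\R^3$, so it is a gradient. The field $\lambda q-\lambda'\zeta\omega$ is tangent to $\pa\Omega$, and it is divergence-free by \eqref{L1}. Hence the last two integrals in \eqref{weak} do not depend on which potential of $\tilde q$ with zero tangential trace is used. It follows that they are invariant under the flows of $Z_1,Z_2$. These flows act on $\cH$, because \eqref{L1} has coefficients independent of $\theta$.

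The first two integrals in \eqref{weak} are local, and their coefficients depend smoothly on the flow parameters. By (A), so does the transported solution. Differentiating gives
\begin{equation}\label{comm}
\|Z^\alpha x\|\leq C\|Z^\alpha L\|_{\cH^*}+C_\alpha\sum_{\beta<\alpha}\big(1+\|U\|_{|\alpha-\beta|+2}\big)\|Z^\beta x\| .
\end{equation}
Induction and interpolation control $q$ in $L^2$, and then $\zeta=D^{-1}q^s$, $R$, $\eta$ and $z$. In the symmetric case $x$ is symmetric by uniqueness, so $D^{-1}$ is applied only to symmetric functions.

Let $\tilde q$ be the curl of a test one-form. By \eqref{dio}, $(\tilde q,D^{-1}\tilde q^s)\in\cH$. Integration by parts in $\theta$ gives $\int(w\times\eta)\cdot\tilde q=-\int(w\wedge R)\tilde\zeta$, so \eqref{weak} becomes \eqref{L2}. Finally, as in \eqref{ode},
\begin{equation}\label{ode2}
\pa_sq^s=-\dv_\theta q^\theta,\qquad\pa_sz_\theta=\pa_\theta z_s+\curl z\times e_s ,
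\end{equation}
which gives the $H^1$ bounds. The average $\av{q^s}$ is constant in $s$, hence zero, so $\zeta=D^{-1}q^s$ is defined for every $s\in K$.
\end{proof}

Since $z_\theta=P_\theta$, equation \eqref{L4} can be solved exactly when $\av R$ is parallel to $\omega$, that is, when $Tm+\cK=0$. We also need $m=0$ on walls. This leads to the second hypothesis.
\begin{itemize}
\item[(B)] For $E=0$, the linear map that sends $(m,v)$ to $Tm+\cK\in L^2(K)$, together with the values of $\cK$ at the walls belonging to $K$, has a right inverse into $L^2(K)\times L^\infty(K)$ of norm at most $C_0$. If $\cV=\{w=0\}$, we also require $\kappa=0$, $\lambda'=0$ and $v=0$.
\end{itemize}

\begin{lemma}\label{newton}
Assume {\rm(A)} and {\rm(B)}, and let $E=\cF(U)$. There is $V\in\cV$ with
\[
\|V\|_r\leq C_r\Gamma^d(1+\|U\|_{r+d}),\qquad\|V\|_1\leq C\Gamma^d\|E\|_d,\qquad\|E+\cF'(U)V\|_0\leq C\Gamma^d\|E\|_d^2 .
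\]
\end{lemma}
\begin{proof}
\textbf{Lipschitz bounds.} By (B) and Lemma \ref{weaklem}, there are $m,v$ of size $C\Gamma^{d_0}\|E\|_{d_0}$ such that $Tm+\cK=0$ almost everywhere and $\cK=0$ at the walls in $K$. Redefine $m=-\cK/T$ on all of $K$.

By Lemma \ref{weaklem}, $q^s,z_\theta,\zeta,m$ are controlled in $L^\infty$. The angular components of \eqref{L3} do not contain $\eta$, and they determine $q^\theta$ from these quantities. So $q$ is controlled in $L^\infty(S')$, and then so are $R$, $\eta$ and $z_s$. Now \eqref{ode2} controls $q^s$ and $z_\theta$ in $\Lip(I)$. Hence, in this order,
\[
\zeta,\qquad m,\qquad R=f^{-1}h^{-1}(z_\theta+\nu e+E_2),\qquad\eta,\qquad\dot f=f\av R\cdot\omega/|\omega|^2
\]
are controlled in $\Lip(K)$, and \eqref{L4} holds for every $s\in K$. At a wall in $K$ we have $q^s=0$ and $m=0$, so $\nu=0$.

\smallskip
\noindent\textbf{The increment.} We extend functions from $\cT$ to $S'$ by linear interpolation in $s$, with value zero at those endpoints of $I$ which are not in $K$. This costs a factor $C\Gamma$ in the Lipschitz norm. Let $\dot y$ and $\sigma_i$ be the extensions of
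\[
\dot y=\frac{\nu\,n}{f\sqrt{\det h}}+\eta^k\pa_kY,\qquad\sigma_i=\vol(\sB-fDY,\dot y,\pa_iY),
\]
and put $\xi=(\pa Y)^{-1}\dot y$. On $\cT$ we have $\xi=\nu\sn+\eta$ almost everywhere. Also $\sB-fDY=(h^{-1}E_2)^k\pa_kY$ there, so $\sigma$ is bilinear in $E_2$ and $\dot y$.

Let $\hat u$ and $\hat b=\sg\hat u$ be the density and the one-form obtained by pulling back $\sB$. By \eqref{sB}, $\hat u-u$ has only $\theta$-components and $\hat b-b$ has only an $s$-component. Since $(\hat b-b)-\sg(\hat u-u)=-E_1$, both are pointwise linear in $E_1$. Therefore
\begin{equation}\label{hat}
\|\hat u-u\|_{L^\infty}+\|\dv\hat u\|_{L^\infty}+\|\curl\hat b-\lambda\hat u-w\|_{L^\infty}\leq C|E_1|_1 ,
\end{equation}
because no $s$-derivative falls on $E_1$.

Let $\alpha=\hat u\times\xi-\sigma\cdot\rmd\theta$ on $S'$ and $\alpha=0$ elsewhere. The components of $\hat u\times\xi$ are $\vol(\sB,\dot y,\pa_aY)$. So $\alpha_\theta$ is Lipschitz, vanishes at both ends of $S'$, and equals $\nu\,\omega\times e_s$ on $\cT$. Likewise $\hat b\cdot\xi=G(\sB,\dot y)$, extended by zero, is Lipschitz. Define $V=(\dot y,\dot u,\dot b,\dot f,\dot w)$ by
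\[
\dot u=q+\curl\alpha,\qquad\dot b=z+\nabla(\hat b\cdot\xi)+\lambda\alpha,\qquad\dot w=v-\kappa\Psi(q)+\lambda'm\omega .
\]
On $\cT$ we have $\dot u^s=q^s-D\nu=0$. Since $\nabla\lambda\times\alpha=\lambda'\nu\omega$, equation \eqref{L2} gives $\curl\dot b=\lambda\dot u+\dot w$. The boundary conditions hold by construction. Thus $V\in\cV$, and $V$ is controlled in the norms $\|\cdot\|_r$. With \eqref{moser}, this gives the first two estimates.

\smallskip
\noindent\textbf{The error.} Dots denote derivatives in the direction $V$. We write $\approx$ for equality up to terms bilinear in $E$ and $\dot y$ whose norm $\|\cdot\|_0$ is at most $C\Gamma^d\|E\|_d^2$. For smooth $Y,\sB,\dot y$, differentiating $\hat b=\sg\hat u$ along $\xi$ and using Cartan's formula gives
\[
\dot\sg\,\hat u=\nabla(\hat b\cdot\xi)+\curl\hat b\times\xi-\sg\big(\curl(\hat u\times\xi)+\xi\dv\hat u\big).
\]
Second derivatives of $Y$ cancel within each term. So this is an algebraic identity in $Y,\sB,\dot y$ and their first derivatives, and it holds almost everywhere for Lipschitz maps. By \eqref{hat} and \eqref{L3},
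\[
\dot E_1=\dot b-\sg\dot u-\dot\sg u\approx z-\sg q-w\times\xi=-E_1 ,
\]
with exact equality outside $S'$.

For $E_2$ we compute on each torus of $\cT$, where all the quantities involved are Lipschitz in $s$. There $\hat b\cdot\xi=b_\theta\cdot\eta$, and $b_\theta$ is closed by \eqref{ode}. Hence, with $\mathcal L$ the Lie derivative on $\T^2$,
\begin{equation}\label{tang}
\pa_\theta(\hat b\cdot\xi)=\mathcal L_\eta b_\theta=f(\mathcal L_\eta h)\omega-fhD\eta+\mathcal L_\eta E_2,\qquad\dot h=\mathcal L_\eta h+\frac{2\nu\,\II}{f\sqrt{\det h}} .
\end{equation}
Substituting in $\dot E_2=\dot b_\theta-\dot fh\omega-f\dot h\omega$ and using \eqref{L4},
\[
\dot E_2=z_\theta+\nu e-h(fD\eta+\dot f\omega)+\mathcal L_\eta E_2\approx-E_2 .\qedhere
\]
\end{proof}

\begin{prop}\label{nm}
Suppose that {\rm(A)} and {\rm(B)} hold for all $U\in U_*+\cV$ with $\|U-U_*\|_d\leq\delta$. There is $c>0$, depending on $\delta$ and on finitely many of the constants above, such that if $\|\cF(U_*)\|_0\leq\epsilon\leq c\Gamma^{-8d}$, then $\cF$ has a zero $U\in U_*+\cV$ with $\|U-U_*\|_r\leq C_r\epsilon^{1/2}$ for all $r$.
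\end{prop}
\begin{proof}
Let $\phi_\vartheta$, $\vartheta\in\R^2$, be the joint flow of $Z_1,Z_2$. It acts on $y$ by translation and on $u,b$ by pullback. It preserves \eqref{lin} and $\cV$, and its norm grows polynomially in $\vartheta$. Take a Schwartz function $\varrho$ with $\hat\varrho=1$ near $0$, and set $\sS_N=\int\varrho(\vartheta)\phi_{\vartheta/N}^*\,\rmd\vartheta$. Integration by parts and Taylor's formula give
\[
\|\sS_NV\|_{r+k}\leq CN^k\|V\|_r,\qquad\|V-\sS_NV\|_r\leq CN^{-k}\|V\|_{r+k}.
\]
The same bounds hold for errors $E$. They imply the interpolation inequalities used above and below.

Let $N_0=\epsilon^{-1/8}\geq c^{-1/8}\Gamma^d$ and $N_{n+1}=N_n^{3/2}$. Put $U_0=U_*$ and $U_{n+1}=U_n+\sS_{N_n}V_n$, with $V_n$ given by Lemma \ref{newton}. We show by induction that $\|U_n-U_*\|_d\leq\delta$ and $\|\cF(U_n)\|_0\leq N_n^{-8}$. Each step multiplies $1+\|U_n\|_{r+d}$ by at most $C_rN_n^{d+1}$, and $\prod_{i<n}N_i\leq N_n^2$. Hence
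\[
\|V_n\|_r+\|\cF(U_n)\|_r\leq C_rN_n^{2d+4}\qquad\text{for every }r .
\]
Interpolating against this bound, we get successively
\[
\|\cF(U_n)\|_d\leq CN_n^{-15/2},\qquad\|V_n\|_1\leq CN_n^{-13/2},\qquad\|V_n\|_r\leq C_rN_n^{-6}.
\]
If $c$ is small, $U_{n+1}$ therefore stays in the ball. By \eqref{moser} and Lemma \ref{newton},
\[
\|\cF(U_{n+1})\|_0\leq C\big(N_n\|\cF(U_n)\|_d^2+N_n^{-7}\|V_n\|_8+\|V_n\|_1^2\big)\leq CN_n^{-13}\leq N_{n+1}^{-8}.
\]
This closes the induction. The sequence converges in every norm, and $\|U-U_*\|_r\leq C_rN_0^{-6}$.
\end{proof}

To verify (A) and (B) we need the coefficients at an exact invariant torus.

\begin{lemma}\label{ident}
Let $Y={\rm id}$ and $f=1$, and let $u,b$ represent a smooth field $B$. Suppose that along a torus $\{s={\rm const}\}$ the field agrees with $\omega(s)$ to first order, $\cJ$ is constant, and $\curl b=\lambda u+w$. Then on this torus
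\begin{equation}\label{star}
h^{-1}\big(e+(w\times\sn)_\theta\big)=\omega'/\cJ-D\sn^\theta .
\end{equation}
If moreover $\cJ=1$, then $T=\omega\wedge\omega'+\av{B\cdot w/|\nabla s|^2}$ and, for $E=0$,
\begin{equation}\label{local}
\av{P\cdot\tilde q-(w\wedge R)\tilde\zeta}=\av{G(q,\tilde q)-\nu\,w\wedge\tilde q^\theta-\tilde\zeta\,w\wedge q^\theta-(w\wedge\omega')\zeta\tilde\zeta}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\sn^s=1/\cJ$ and $b\cdot\sn=0$ on the torus. By Cartan's formula, $(\mathcal L_\sn b)_\theta=\lambda\omega\times e_s+(w\times\sn)_\theta$. By the Leibniz rule, the same quantity equals $2\II\omega/\sqrt{\det h}+h[\sn,B]$. Since $[\sn,B]=\omega'/\cJ-D\sn^\theta$, we obtain \eqref{star}.

Let $\cJ=1$. Then $\det h=|\nabla s|^2$ and $\omega\wedge h^{-1}(w\times e_s)=-B\cdot w/\det h$, which gives $T$. Also $h^{-1}(Gq)_\theta=q^\theta-q^s\sn^\theta$, so
\[
R=q^\theta+\nu\omega'-D(\nu\sn^\theta),\qquad(w\times\sn)\cdot\tilde q=-w\wedge\tilde q^\theta+(w\wedge\sn^\theta)D\tilde\zeta .
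\]
In \eqref{local} the terms containing $\sn^\theta$ add up to $D(\nu\tilde\zeta\,w\wedge\sn^\theta)$, whose average is zero.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2}.}
Here $K$ and $\Gamma$ are fixed, $\kappa=0$, $\cV=\{w=0\}$, and no wall belongs to $K$. Since $K$ is perfect, $B_*$ agrees with $\omega(s)$ to first order on $\cT$. Then $\dv B_*=0$ gives $D\cJ=0$, so $\cJ=\cJ(s)$ on $\cT$. By \eqref{star}, the coefficients of $B_*$ satisfy
\begin{equation}\label{star2}
h^{-1}e=\omega'/\cJ-D\sn^\theta,\qquad T=\omega\wedge\omega'/\cJ\neq0 .
\end{equation}
Define $w_1\in L^\infty(K;\R^2)$ by $w_1\wedge\omega=\pi$ and $w_1\wedge\omega'=-\cJ$. The curl of the one-form $\chi\int_0^sw_1\times e_s$ is $w_1$ plus a smooth, compactly supported, divergence-free field. Subtracting a smooth potential of the latter gives $b_1$ with $\curl b_1=w_1$. If $u_*,b_*$ represent $B_*$, then $U_*=(0,u_*,b_*+tb_1,1,tw_1)$ is a state, and $\|\cF(U_*)\|_0\leq Ct$.

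We check (A) in the norm $\|q\|^2+t\|\zeta\|^2$. Every term of $\cB_U$ that pairs $\zeta$ with $\tilde q$, or $q$ with $\tilde\zeta$, has a factor $t$, and so has norm $O(t^{1/2})$. The contribution of $D\sn^\theta$ in \eqref{star2} is of this kind after an integration by parts. By the choice of $w_1$,
\[
\cB_U=\cB^t+O(t^{1/2}+\delta),\qquad\cB^t(x,\tilde x)=\int_\Omega\big(\sg_*q\cdot\tilde q-\lambda q\cdot\sA\tilde q\big)+t\int_\cT\zeta\tilde\zeta ,
\]
where $\sg_*$ corresponds to $Y={\rm id}$. The operator $\cB^t$ is coercive plus compact, so it suffices to bound it from below for small $t$. Suppose $t_n\to0$, $\|x_n\|=1$ and $\|\cB^{t_n}x_n\|\to0$. Testing with curls of test forms shows that every weak limit $q\in\cX$ of $q_n$ solves $\curl(\sg_*q)=\lambda q$. So $q=0$ and $\sA q_n\to0$ in $L^2$. Then $\cB^{t_n}(x_n,x_n)\geq c-o(1)$, a contradiction. Thus (A) holds for small $t$ and $\delta$, with a uniform constant.

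For $v=0$ and $E=0$, the functional $L$ and its $Z$-derivatives have norm $O(t^{1/2})\|m\|_{L^2}$. By \eqref{comm} and $\zeta=D^{-1}q^s$, we get $\|\cK\|_{L^2}\leq Ct^{1/2}\|m\|_{L^2}$. Hence $m\mapsto Tm+\cK$ is invertible, which is (B).

Proposition \ref{nm} gives a zero of $\cF$ within $O(t^{1/2})$ of $U_*$, with $w=tw_1$. Lemma \ref{zero} gives the equilibrium and its pressure. The bound on $B-B_*$ follows from \eqref{sB} in $S'$, and from elliptic estimates outside. \qed

\medskip
For Theorem \ref{thm1} the current is not small, and the estimates must be uniform as the gaps close. Let $G_0$ be the Euclidean metric, let $u_0,b_0$ represent $B_0$, take $t=1$, and set
\[
K_\gamma=\{s\in[\gamma,1-\gamma]:\ \eqref{dio}\text{ holds with }\tau=2\}.
\]
Shear implies $|\omega\cdot k|+|\omega'\cdot k|\geq c|k|$. So each $k$ removes a set of measure $O(\gamma|k|^{-3})$, and $|[0,1]\setminus K_\gamma|\leq C\gamma$. Below, $K$ is either $K_\gamma$ or the set $K_\gamma^+$ obtained by adding the walls of $S$. We begin by flattening the pressure in the gaps. This changes the current by $O(1)$, so $B_0$ itself is not an approximate solution.

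\begin{lemma}\label{approx}
For $G=G_0$ and small $\gamma$, there are an admissible function $\lambda$ and a symmetric state $U_\gamma$ with $\|U_\gamma\|_r\leq C_r$ and $\|\cF(U_\gamma)\|_0\leq C\gamma$, whose map $Y$ is uniformly bi-Lipschitz. Outside $S$ they agree with $\lambda_0$ and $B_0$. The quantities $y$, $f-1$, $\lambda-\lambda_0$ are $O(\gamma)$. Almost everywhere on $\cT$, so are $\pa_sy$, $f'$, $w-w_0$ and $\lambda'-\lambda_0'$. These bounds hold with all $\theta$-derivatives.
\end{lemma}
\begin{proof}
Let $h_0,e_0,\sn_0$ be the coefficients of $B_0$ on all of $S$, and let $\nu_0=\omega\wedge\omega'/T_0>0$. By Lemma \ref{ident}, $\av{\nu_0h_0^{-1}e_0}-\omega'$ is parallel to $\omega$. Hence there are a smooth function $\varphi_0(s)$ and a smooth symmetric field $\eta_0$ with
\begin{equation}\label{gap}
D\eta_0+\varphi_0\omega+\omega'=\nu_0h_0^{-1}e_0 .
\end{equation}
Let $\xi=e_s$ for $s\in K$ and $\xi=\nu_0\sn_0+\eta_0$ for $s\notin K$. On $S$ define
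\begin{gather*}
y=\int_0^s(\xi-e_s)-s\int_0^1(\xi-e_s),\qquad f=1+\int_{[0,s]\setminus K}\varphi_0,\qquad u=\xi^s\omega,\\
\lambda=\lambda_0(0)+\int_0^s\mathbf 1_K(\lambda_0'+c_1),\qquad w=\mathbf 1_K(w_0+c_2),\qquad b_s=b_0\cdot\xi+c_3(\theta).
\end{gather*}
Obtain $b_\theta$ from the second equation of \eqref{ode}, starting from $(b_0)_\theta$ at $s=0$. Choose $c_1,c_2,c_3$ so that
\[
\lambda(1)=\lambda_0(1),\qquad\int_0^1(\lambda u+w-j)\,\rmd s=0,\qquad\int_0^1(b-b_0)_s\,\rmd s=0 .
\]
All three are $O(\gamma)$. Then $b_\theta-(b_0)_\theta$ is $O(\gamma)$ and vanishes at $s=1$, and $b_\theta$ stays closed on each torus. So \eqref{lin} holds on $\Omega$. The component $Y^s$ depends only on $s$, with derivative bounded below, and $Y^\theta-\theta=O(\gamma)$. Thus $Y$ is uniformly bi-Lipschitz.

Since $\pa_sY=\xi+O(\gamma)$, we have $\cJ=\xi^s+O(\gamma)$ and $(\sg u)_a=b_0\cdot\pa_aY+O(\gamma)$. This gives $E_1=O(\gamma)$. The expression $E_2=b_\theta-fh\omega$ is defined on all of $S$ and vanishes at $s=0$. On $K$ its $s$-derivative is $O(\gamma)$ almost everywhere, because $(b_0)_\theta=h_0\omega$. Off $K$, the computation \eqref{tang} with $\pa_sY$ in place of $\dot y$ gives
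\[
\pa_sE_2=\nu_0e_0-h_0(D\eta_0+\varphi_0\omega+\omega')+O(\gamma),
\]
which is $O(\gamma)$ by \eqref{gap}.
\end{proof}

\begin{lemma}\label{unif}
There are $\kappa,C_0,\delta,\gamma_0>0$ such that the following holds whenever $\gamma\leq\gamma_0$ and $\|U-U_\gamma\|_d+\|G-G_0\|_{C^{d+3}}\leq\delta$. For $K=K_\gamma$, conditions {\rm(A)} and {\rm(B)} are satisfied. If $G=G_0$ and $U$ is symmetric, they are also satisfied for $K=K_\gamma^+$.
\end{lemma}
\begin{proof}
\textbf{Proof of (A).} We have $T=T_0+O(\gamma+\delta)$. On $\cT$ the coefficients of \eqref{weak} are within $O(\gamma+\delta)$ of those of $B_0$, and off $\cT$ the matrix $\sg$ is uniformly positive. By \eqref{local} and (S1), the first two integrals in \eqref{weak} define a uniformly coercive form on $\cH$. The other two are compact. So $\cB_U$ is Fredholm of index zero, and we need only a lower bound.

If no choice of constants works, there are $\kappa_n\to\infty$, $\gamma_n,\delta_n\to0$, corresponding operators $\cB_n$, and $x_n$ with $\|x_n\|=1$ and $\|\cB_nx_n\|\to0$. Extend $\zeta_n$ by zero and pass to a weak limit $x=(q,\zeta)$. From $D\zeta_n=\mathbf 1_{K_n}q_n^s$ we get $D\zeta=q^s$ on $S$. Testing with $x_n$ shows that $\kappa_n\|\Psi(q_n)\|^2_{L^2(K_n)}$ is bounded. Since $\Psi(q_n)\to\Psi(q)$ uniformly, $\Psi(q)=0$. Thus $x\in\cH_0$.

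Any $\tilde x\in\cH_0$ restricts to an admissible test pair, for which the term containing $\kappa_n$ vanishes. The coefficients converge boundedly and in measure, so \eqref{local} gives $W(x,\tilde x)=0$ in the limit. By (S2), $x=0$, and so $\sA q_n\to0$ in $L^2$. The term containing $\kappa_n$ in $\cB_n(x_n,x_n)$ is nonnegative. Hence $\cB_n(x_n,x_n)\geq c-o(1)$, a contradiction. We now fix $\kappa$.

\smallskip
\noindent\textbf{Proof of (B) without walls.} Write $\cK=\cK(m,v)$, and first let $U=U_\gamma$. For $m\in C_c^\infty(0,1)$ put $v_m=\mathbf 1_K(mw_0)'$. Note that $w_0\wedge\av{\tilde q^\theta}=w_0\cdot\Psi(\tilde q)'$. By \eqref{local}, the right side $L$ corresponding to $(m,v_m)$ is
\[
L(\tilde x)=\int_K\big(mw_0\cdot\Psi(\tilde q)\big)'\rmd s+O(\gamma)\|m\|_{C^1}\|\tilde x\| .
\]
The same integral over $[0,1]$ vanishes, so $\|L\|\leq C\gamma^{1/2}\|m\|_{C^1}$. By (A) and \eqref{star},
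\begin{equation}\label{smoothm}
Tm+\cK(m,v_m)=(\omega\wedge\omega')m+O(\gamma^{1/2})\|m\|_{C^1}\qquad\text{in }L^2(K).
\end{equation}

Now let $\psi\in L^2(K)$. By Lemma \ref{weaklem} in the symmetric case, $\cK(\psi/T,0)$ extends by interpolation to a function on $[0,1]$ with $C^{1/2}$ norm at most $C\|\psi\|_{L^2}$, uniformly in $\gamma$. Bounded sets in $C^{1/2}$ are precompact in $L^2$. So there is an orthogonal projection $\Pi$ onto a finite-dimensional subspace of $C_c^\infty(0,1)$, independent of $\gamma$, with $\|(1-\Pi)\cK(\psi/T,0)\|_{L^2}\leq\frac14\|\psi\|_{L^2}$. Set
\[
m_1=-\frac{\Pi\,\cK(\psi/T,0)}{\omega\wedge\omega'},\qquad m=\frac\psi T+m_1,\qquad v=v_{m_1}.
\]
By \eqref{smoothm}, $\|Tm+\cK(m,v)-\psi\|_{L^2}\leq\frac13\|\psi\|_{L^2}$ for small $\gamma$. Since $z_\theta=P_\theta$, the $L^2$ function $\cK$ is computed from $x$ without using $D^{-1}$. So, by (A), passing from $(U_\gamma,G_0)$ to $(U,G)$ changes $Tm+\cK$ by $O(\delta)\|\psi\|_{L^2}$, uniformly in $\gamma$. A Neumann series gives the right inverse.

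\smallskip
\noindent\textbf{Proof of (B) with walls.} Let $U$ be symmetric. By Lemma \ref{weaklem}, the right inverse just built produces wall values of size $O(\|\psi\|_{L^2})$. Suppose $s=1$ is a wall. For small $\rho$ and $\gamma\ll\rho$, let $K^\rho=K\cap[1-\rho,1]$, and take $m=0$ and $v=|K^\rho|^{-1}\mathbf 1_{K^\rho}\bar v$. Here $\bar v\in\R^2$ is a bounded vector with $\omega\wedge\av{h^{-1}}(\bar v\times e_s)=1$ at $s=1$.

Since $\Psi(\tilde q)(1)=0$, we have $\|L\|\leq C\rho^{1/2}$, and $ZL=0$. By \eqref{comm}, $q$ and $z$ are $O(\rho^{1/2})$ in $L^2$, together with their first few angular derivatives. Then \eqref{ode2} gives, uniformly in $s$,
\[
\zeta=O(\rho^{1/2}),\qquad z_\theta=\int_0^sv\times e_s+O(\rho^{1/2}).
\]
So $\cK(1)=1+O(\rho^{1/2})$, while $\cK$ is $O(\rho^{1/2})$ in $L^2(K)$ and at the other wall. A wall at $s=0$ is handled in the same way. Adding multiples of these solutions adjusts the wall values, up to a relative error $O(\rho^{1/2})$. We fix $\rho$ small and use a Neumann series once more.
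\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
We apply Proposition \ref{nm} twice. First take $G=G_0$, $K=K_\gamma^+$, $U_*=U_\gamma$ and symmetric increments. Here $\Gamma$ is independent of $\gamma$. For small $\gamma$, Lemmas \ref{approx} and \ref{unif} give an exact symmetric solution $U_\gamma'$ with $\|U_\gamma'-U_\gamma\|_r\leq C_r\gamma^{1/2}$.

Next take $G=\Phi^*G_0$, $K=K_\gamma$, $U_*=U_\gamma'$ and arbitrary increments. Now $\Gamma=\gamma^{-2}$ and $\|\cF(U_*)\|_0\leq C\ve$. Lemma \ref{unif} applies in the ball of radius $\delta/2$ about $U_*$. The smallness condition involves only a fixed number of derivatives of $G$, and this determines $\ell$. The condition holds for $\gamma=C\ve^{1/(16d)}$ with $C$ large. We obtain a zero $U$ with $\|U-U_\gamma\|_d\leq C\gamma^{1/2}$, and Lemma \ref{zero} gives a Cantor equilibrium for $G$, which $\Phi$ carries to $\Phi(\Omega)$.

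It remains to compare it with $B_0$. By Lemma \ref{approx}, \eqref{ode} and \eqref{sB}, the functions $Y-{\rm id}$, $\sB-B_0$ and $p\circ Y-p_0$ are uniformly Lipschitz and $O(\gamma^{1/2})$ on $S'$, for a suitable additive constant in $p$. Their gradients are $O(\gamma^{1/2})$ almost everywhere on $\cT\cup(S'\setminus S)$. Hence $\nabla(B-B_0)$ and $\nabla(p-p_0)$ are bounded on $S'$. They are $O(\gamma^{1/2})$ except on the image of the gaps and near $\pa S$, a set of measure $O(\gamma^{1/2})$. Outside $S'$, elliptic estimates give $B-B_0=O(\gamma^{1/2})$ in $C^1$. The $H^1$ differences are thus $O(\gamma^{1/4})$, and the theorem holds with $a=1/(64d)$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
We first identify $W$, for any $\Omega$. Let $\xi$ be smooth, divergence-free and tangent to $\pa\Omega$, and let $q=\curl(\xi\times B_0)$ and $\zeta=\xi^s$. In $S$ we have $q^s=D\zeta$ and $q^\theta=D\xi^\theta-\zeta\omega'$. So for every $v(s)$,
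\[
\av{(v\times\xi)\cdot q}=-\av{2\zeta\,v\wedge q^\theta+(v\wedge\omega')\zeta^2}.
\]
Taking $v=w_0$ and using $\xi\times B_0$ as the potential of $q$, we find
\begin{equation}\label{classical}
W(x,x)=\int_\Omega|q|^2-\xi\cdot(\curl B_0\times q).
\end{equation}
When $\Omega=S$, taking $v=j$ turns this into
\begin{equation}\label{hamada}
W(x,x)=\int_S|q|^2-2\zeta\,j\wedge q^\theta-(j\wedge\omega')\zeta^2 .
\end{equation}

In that case smooth displacements are dense in $\cH_0$, so \eqref{hamada} holds on all of $\cH_0$. To see this, expand in Fourier series in $\theta$. The zero mode vanishes. For $k\neq0$, the coefficient $q_k^s=2\pi i(\omega\cdot k)\zeta_k$ lies in $H_0^1(0,1)$ and vanishes at the zeros of $\omega\cdot k$, which are simple and finite in number. Approximate it in $H^1$, and $k\wedge q_k^\theta$ in $L^2$, by smooth functions vanishing near these zeros and near the endpoints. The divergence condition determines $k\cdot q_k^\theta$, and $\zeta_k$ converges in $L^2$ by Hardy's inequality. For the approximants, $\xi^s=\zeta$ and $\xi^\theta=D^{-1}(q^\theta+\zeta\omega')$ are smooth, and $\dv\xi=0$ because $D\dv\xi=\dv q=0$.

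In the flat channel, $j=(-(\omega^2)',(\omega^1)')$, so $-v\wedge\omega'=v\cdot j$ for all $v$. Thus \eqref{hamada} equals $\int|q+\zeta\,j\times e_s|^2$. If this vanishes, then $D\zeta=q^s=0$. Almost every torus is nonresonant, so $\zeta=0$, and then $q=0$. This proves (S2).

Finally, take $\lambda_0=j\cdot\omega/(2|\omega|^2)$, which does not vanish since $j\cdot\omega=-\omega\wedge\omega'$. Then $T_0=\frac12\omega\wedge\omega'$, and the form in (S1) is
\[
\big\langle|q+\zeta\,w_0\times e_s|^2+\lambda_0^2|\omega|^2\zeta^2\big\rangle ,
\]
which is coercive. \qed

\end{document}
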